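\documentclass[12pt,a4paper]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.6cm]{geometry}
\usepackage{hyperref}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\G}{\mathbb{G}}
\newcommand{\pP}{\mathbb{P}}
\newcommand{\pE}{\mathbb{E}}
\newcommand{\Prw}{\operatorname{P}}
\newcommand{\Erw}{\operatorname{E}}
\newcommand{\e}{\varepsilon}
\newcommand{\ee}{\mathrm{e}}
\newcommand{\dt}{\,\mathrm{d}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Cov}{\operatorname{Cov}}
\newcommand{\sym}{\operatorname{sym}}
\newcommand{\osc}{\operatorname{osc}}
\newcommand{\Ph}{\hat{\Pi}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cond}{\mathbf{C}}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
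\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{corollary}{Corollary}[section]
\renewcommand{\labelenumi}{{\rm (\roman{enumi})}}

\begin{document}

\title{A Quenched Invariance Principle for Random Walks\\ in Weakly Disordered Environments}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider nearest neighbor random walks on $\Z^d$, $d\geq 2$, in an i.i.d.\
environment whose transition probabilities are close to those of simple random
walk. No symmetry or centering is imposed. We prove a quenched invariance
principle with deterministic velocity and nondegenerate covariance. Either
Sznitman's condition $(T')$ holds, or the velocity vanishes. In the second case
we obtain rates of convergence for exit laws and mean sojourn times in balls.
In particular, small isotropic perturbations of simple random walk are
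diffusive in the marginal dimension two.
\end{abstract}

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{The model}

\subsubsection{General description}
Let $d\geq2$, and let $\mathcal P$ be the simplex of probability vectors indexed
by the $2d$ unit vectors of $\Z^d$. An environment is a family
$\omega=(\omega_x)_{x\in\Z^d}$ of elements of $\mathcal P$. We sample it from a
product measure $\pP=\mu^{\otimes\Z^d}$, with expectation $\pE$. The
\emph{random walk in random environment} (RWRE) is the Markov chain $(X_n)$
which steps from $x$ to $x+e$ with probability $\omega_x(e)$. Its quenched law
and expectation, for the starting point $x$, are $\Prw_{x,\omega}$ and
$\Erw_{x,\omega}$. Integrating over $\omega$ gives the averaged law. We write
$\tau_L$ for the exit time from the ball $V_L=\{x\in\Z^d:|x|\leq L\}$.

\subsubsection{Additional requirements}
We keep the labels of Baur~\cite{Ba13}. Our only hypothesis is the following.
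\begin{itemize}
\item $\mathbf{A0}(\e)$: almost surely, $|\omega_0(e)-1/(2d)|\leq\e$ for all $e$.
\end{itemize}
Two further conditions from~\cite{Ba13} are mentioned only for comparison.
Isotropy, or $\mathbf{A1}$, is the invariance of $\mu$ under all linear
isometries of the lattice. Condition $\mathbf{A2}$ rules out strong traps by
asking that $\pP(\Erw_{0,\omega}[\tau_L]>(\log L)^4L^2)\leq L^{-8d}$ for large
$L$.

\subsection{Informal description of the results}
For every $d\geq2$ we find $\e_0>0$ such that $\mathbf{A0}(\e_0)$ has the
following consequences.
\begin{enumerate}
\item There is a deterministic $v\in\R^d$ such that, in almost every
environment, $X_n-nv$ converges under diffusive scaling to a nondegenerate
Brownian motion (Theorem~\ref{thm:ip}).
\item Either Sznitman's ballisticity condition $(T')$ holds, or $v=0$. The
latter is the case if $\mu$ is invariant under the single map $e\mapsto-e$.
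\item If $v=0$, the exit law from $V_L$ and the normalized mean sojourn time
converge to their Brownian counterparts. Our error bounds are powers of $L$ for
$d\geq3$ and powers of $\log L$ for $d=2$ (Theorem~\ref{thm:exit}).
\item If $d\geq3$, the walk is transient, and $v=0$ implies $\mathbf{A2}$
(Corollary~\ref{cor}).
\end{enumerate}
The range of dimensions in (i) cannot be enlarged, since for $d=1$ arbitrarily
weak disorder can produce Sinai's subdiffusive behavior~\cite{Si}.

\subsection{Discussion of this work}
Our starting point is~\cite{Ba13}. There, for $d\geq3$ and under $\mathbf{A1}$,
exit laws are compared with those of simple random walk. Under the additional
assumption $\mathbf{A2}$, the normalized mean sojourn times are shown to have
deterministic lower and upper limits $D_1,D_2$ close to one. That paper asks for
a proof of $\mathbf{A2}$, for a central limit theorem, for a weakening of
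$\mathbf{A1}$ to reflection invariance, and for a treatment of $d=2$. It also
conjectures $D_1=D_2$. The results above answer these questions, and they need
no symmetry at all.

The proof has three main ingredients.
\begin{itemize}
\item We observe the walk at exponential times instead of exit times. The
resulting kernels solve a closed quadratic differential equation in the scale,
and there is no boundary layer. The mean drift enters as a deterministic
parameter. Either it stays small forever, or it comes to dominate the
fluctuations, and then the walk is ballistic.
\item For $d=2$ the linearized equation does not contract the disorder. We
expand to third order and show that the variance $\gamma$ of the coarse grained
drift decreases at rate at least $\gamma^2/2$ per unit of logarithmic scale, up
to smaller errors. By comparing two scales which are both far above the scale
where the expansion starts, we avoid computing any non-universal term.
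\item A separate recursion shows that $L^{-2}\Erw_{x,\omega}[\tau_L]$ has
bounded moments of high order, provided only that balls of each size look
Brownian with probability close to one. As a result, we need no hierarchy of
levels of badness.
\end{itemize}
Several ideas are borrowed. Renormalization with a running diffusivity and a
simultaneous control of traps goes back to Bricmont and Kupiainen~\cite{BK}.
Measuring the perturbation in an operator norm that includes regularity is taken
from Sznitman and Zeitouni~\cite{SZ}. The principle that one bad region heals,
while two are too unlikely, is used in the form given to it
in~\cite{BZ,Ba13}. Differential equations in the scale are a standard device of
renormalization theory, see Polchinski~\cite{Po} and Duch~\cite{Du}. The decay
of the disorder in $d=2$ was predicted by Luck~\cite{Lu}, Derrida and
Luck~\cite{DL} and Fisher~\cite{Fi}. Section~\ref{sec:two} is a rigorous,
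anisotropic version of their one-loop computation.

\subsection{A brief history}

\subsubsection{Non-ballistic walks}
For $d\geq3$, the quenched invariance principle under $\mathbf{A0}(\e)$ and
$\mathbf{A1}$ is due to Bricmont and Kupiainen~\cite{BK}. Sznitman and
Zeitouni~\cite{SZ} proved it for isotropic diffusions, and Fehrman~\cite{Fe}
obtained algebraic rates of homogenization in that setting. Exit laws were
studied by Bolthausen and Zeitouni~\cite{BZ} and in~\cite{Ba13}, and then under
invariance in all coordinate reflections by Baur and Bolthausen~\cite{BB}.
Baur~\cite{Ba16} proved an invariance principle for reflection invariant
environments which are in addition balanced in one direction. All these works
need $d\geq3$. The two-dimensional isotropic problem is discussed in
Bolthausen's lectures~\cite{Bo}, but we know of no earlier proof of diffusivity.
Outside the perturbative regime, invariance principles are known for balanced
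environments (Lawler~\cite{La}) and for certain high-dimensional models with cut
points (Bolthausen, Sznitman and Zeitouni~\cite{BSZ}).

\subsubsection{Ballistic walks}
Sznitman~\cite{Sz02} introduced $(T')$. Under this condition the quenched
invariance principle was proved by Rassoul-Agha and Sepp\"al\"ainen~\cite{RS}
and by Berger and Zeitouni~\cite{BeZ}. Berger, Drewitz and
Ram\'irez~\cite{BDR} reduced $(T')$ to a polynomial estimate in one box. We use
these results. At weak disorder and for $d\geq3$, Sznitman~\cite{Sz03} verified
$(T')$ when the mean local drift exceeds a power of $\e$. The examples
of~\cite{BSZ} show that the mean local drift alone does not decide whether
$v=0$. A recent preprint~\cite{OA} states that directional transience implies
ballisticity for all uniformly elliptic i.i.d.\ environments with $d\geq2$. That
statement does not concern the zero speed regime, and we do not use it.

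\subsection{Open problems for our model}
Our exit law estimate tests against smooth functions. We do not extend the
unsmoothed and locally smoothed total variation bounds of~\cite{BZ,Ba13,BB},
which are finer in the cases where they apply. Our exponents are not optimized.
We also do not decide whether the walk with $v=0$ is recurrent for $d=2$.

\section{Basic notation and main results}

\subsection{Basic notation}

\subsubsection{Sets and kernels}
We put $V_t(x)=\{y\in\Z^d:|y-x|\leq t\}$ and write $\tau_V$ for the exit time
from $V$. The balls $V_t(z)$ with centers in the grid
$\G_t=\lfloor t/\sqrt d\rfloor\Z^d$ cover $\Z^d$. For matrices, $|\cdot|$ is the
operator norm and $\sym$ is the symmetric part. The norm of $L^p(\pP)$ is
$\|\cdot\|_{(p)}$.

Kernels $F(x,y)$ on $\Z^d$ act on functions and are multiplied as matrices. We
set $\|F\|=\sup_x\|F(x,\cdot)\|_1$, and we define the drift and the second
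moment by
\[
m_F(x)=\sum_yF(x,y)(y-x),\qquad M_F(x)=\sum_yF(x,y)(y-x)\otimes(y-x).
\]
The kernel $U_t(x,\cdot)$ is the uniform distribution on $V_t(x)$. The gradient
$\nabla$ has components $\nabla_if(x)=(f(x+e_i)-f(x-e_i))/2$. In upper bounds,
$\nabla^j$ stands for any product of $j$ symmetric or one-sided differences.

\subsubsection{Parameters}
For large $r$ let
\[
\eta(r)=\begin{cases}(\log r)^{-9/20}&\text{if }d=2,\\
r^{-1/1000}&\text{if }d\geq3.\end{cases}
\]
This is the error we allow at scale $r$. We also put
\[
\ell(r)=(\log\eta(r))^2,\quad K(r)=\eta(r)^{-100},\quad
\sigma(r)=\eta(r)^8r,\quad\chi(r)=\eta(r)\wedge(\log r)^{-5/4}.
\]

\subsubsection{Coarse grained random walks}
Let $(Y_u)_{u\geq0}$ be the RWRE with jumps at the times of a unit rate Poisson
process. It has the same exit laws and mean exit times as $(X_n)$. With $T_r$ an
independent exponential time of mean $r^2$, put
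\[
\Pi_r(x,y)=\Prw_{x,\omega}(Y_{T_r}=y).
\]
The kernel $\Ph_r$ is defined in the same way, except that the walk is also
stopped when it leaves $V_{\ell(r)r}(x)$. In that case we say that the step is
\emph{cut}. Using a new exponential time for each step, we always realize the
$\Ph_r$-chain along the path of $Y$.

Let $\cS$ be the set of symmetric matrices $\Sigma$ with
$|d\Sigma-I|\leq1/(20d)$. The \emph{reference walk} with covariance
$\Sigma\in\cS$ makes each of the jumps
$\pm(e_i+\operatorname{sgn}(\Sigma_{ij})e_j)$, $i<j$, at rate
$|\Sigma_{ij}|/2$, and each of the jumps $\pm e_i$ at rate
$(\Sigma_{ii}-\sum_{j\neq i}|\Sigma_{ij}|)/2$. Its heat kernel is $H_u$. Its
analogs of $\Pi_r$ and $\Ph_r$ are $Q_r=Q_r^\Sigma$ and $\hat Q_r$.

The running covariance is
\[
\Sigma(r)=r^{-2}\,\pE[M_{\Ph_r}(0)].
\]
For $d=2$ we also need the strength of the disorder at scale $r$. We set
\begin{gather*}
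\Gamma(r)=r^{-4}\sum_x\Cov\bigl(m_{\Ph_r}(0),m_{\Ph_r}(x)\bigr),\\
D(\Sigma)=\frac{\Sigma^{-1}}{\pi\sqrt{\det\Sigma}},\qquad
\gamma(r)=\tr\bigl(\Gamma(r)D(\Sigma(r))\bigr).
\end{gather*}
The matrix $\Gamma(r)$ is symmetric and nonnegative definite.

\subsubsection{Constants}
Positive constants $c,C$ depend only on $d$ and may change from line to line.
The initial scale $L_0$ is taken large in terms of all of them, usually without
comment. We always have $\e\leq1/(4d)$.

\subsection{Main results}
Suppose $\Sigma(r)\in\cS$. A point $x$ is \emph{$r$-good} if
\begin{align}
\bigl\|(\Ph_r-Q_r^{\Sigma(r)})U_{\sigma(r)}(x,\cdot)\bigr\|_1&\leq\eta(r),
\label{G1}\\
\|\Ph_r(x,\cdot)-\Ph_r(y,\cdot)\|_1&\leq\eta(r)^2
\quad\text{for all }y\in V_{\sigma(r)}(x).\label{G2}
\end{align}
A ball $V_r(z)$ is \emph{bad} if one of its points is not $r$-good. We say that
$\cond(L_1)$ holds if $|\Sigma(L_0)-I/d|\leq\chi(L_0)$ and, for all
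$r\in[L_0,L_1]$,
\begin{itemize}
\item[(C1)] $|\Sigma(r)-\Sigma(r')|\leq\chi(r)$ whenever
$L_0\vee(r/2)\leq r'\leq r$,
\item[(C2)] $\pP(V_r\text{ is bad})\leq K(r)^{-100d}$,
\item[(C3)] $\gamma(r)\leq3/\log r$, if $d=2$.
\end{itemize}
Summing (C1) over dyadic scales gives
$|\Sigma(r)-I/d|\leq C(\log L_0)^{-1/4}$. In particular, $\Sigma(r)\in\cS$.

Recall that $(T')$ holds in direction $l$ if, for all $\alpha\in(0,1)$, all
$b>0$ and all $l'$ near $l$, the averaged probability that $X_n\cdot l'$ falls
below $-bR$ before exceeding $R$ decays exponentially in $R^\alpha$. The theorems
rest on the following induction step.

\begin{proposition}\label{prop:main}
Let $d\geq2$. For every sufficiently large $L_0$ there is $\e_0>0$ such that,
under $\mathbf{A0}(\e_0)$,
\begin{enumerate}
\item $\cond(L_0^3)$ holds;
\item if $\cond(L_1)$ holds for some $L_1\geq L_0^3$, then $\cond(2L_1)$ holds
or $(T')$ holds in some direction.
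\end{enumerate}
\end{proposition}

\begin{theorem}[Invariance principle]\label{thm:ip}
For every $d\geq2$ there is $\e_0>0$ with the following property. If
$\mathbf{A0}(\e_0)$ holds, there are $v\in\R^d$ and a positive definite matrix
$\Sigma_\infty$ such that, for $\pP$-almost all $\omega$, the process
\[
n^{-1/2}\bigl(X_{\lfloor nt\rfloor}-ntv\bigr),\qquad t\geq0,
\]
converges in law under $\Prw_{0,\omega}$, in the Skorokhod topology, to Brownian
motion with covariance $\Sigma_\infty$. Moreover, $v\neq0$ if and only if $(T')$
holds in some direction.
\end{theorem}

Every lattice symmetry of $\mu$ preserves $v$ and $\Sigma_\infty$. Hence $v=0$
if $\mu$ is invariant under $e\mapsto-e$. Under $\mathbf{A1}$, the matrix
$\Sigma_\infty$ is in addition a multiple of $I$.

For $f\in C^4_b(\R^d)$, let $h_f$ solve $\tr(\Sigma_\infty D^2h_f)=0$ in the
unit ball with boundary values $f$.

\begin{theorem}[Exit laws and mean sojourn times]\label{thm:exit}
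In the setting of Theorem~\ref{thm:ip}, assume $v=0$. For large $L$, the
following holds with probability at least $1-K(L)^{-90d}$. For all
$R\in[L,2L]$, $x\in V_R$ and $f\in C_b^4(\R^d)$,
\begin{align*}
\bigl|\Erw_{x,\omega}[f(X_{\tau_R}/R)]-h_f(x/R)\bigr|
&\leq\eta(L)^{4/9}\|f\|_{C^4},\\
\Bigl|\Erw_{x,\omega}[\tau_R]-\frac{R^2-|x|^2}{\tr\Sigma_\infty}\Bigr|
&\leq\eta(L)^{4/9}R^2 .
\end{align*}
Almost surely, these bounds hold for all large $L$. Furthermore,
$\Sigma_\infty\to I/d$ as $\e\to0$, uniformly over the laws with $v=0$ which
satisfy $\mathbf{A0}(\e)$.
\end{theorem}

For $d=2$ the error is $(\log L)^{-1/5}$. For $d\geq3$ it is $L^{-1/2250}$, and
the exceptional probability is $L^{-9d}$.

\begin{corollary}\label{cor}
In the setting of Theorem~\ref{thm:ip}, let $d\geq3$. Then the RWRE is transient
in almost every environment. If $v=0$, then $\mathbf{A2}$ holds, and almost
surely
\[
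\lim_{L\to\infty}\ \sup_{|x|\leq L^3}\ \sup_{y\in V_L(x)}
L^{-2}\Erw_{y,\omega}[\tau_{V_L(x)}]=1/\tr\Sigma_\infty .
\]
\end{corollary}

\subsection{Perturbation expansion}
Fix $\Sigma\in\cS$ and put $\Delta_r=\Pi_r-Q_r$. If $\mathcal L$ is the
generator of $Y$, then $\Pi_r=(1-r^2\mathcal L)^{-1}$. Therefore, for $s\leq r$
and $a=s^2/r^2$,
\begin{equation}\label{resolvent}
\Pi_r=\Pi_s\bigl(a+(1-a)\Pi_r\bigr),\qquad
r\partial_r\Pi_r=2(\Pi_r^2-\Pi_r).
\end{equation}
The same identities hold for $Q_r$. Define
\[
S_{r,s}=Q_rQ_s^{-1}=a+(1-a)Q_r,\qquad\cT_{r,s}F=a^{-1}S_{r,s}FS_{r,s}.
\]
Then $\cT_{r,s}\cT_{s,t}=\cT_{r,t}$. By~\eqref{resolvent},
\[
s\partial_s\bigl(s^{-2}Q_s^{-1}\Delta_sQ_s^{-1}\bigr)
=2s^{-2}Q_s^{-1}\Delta_s^2Q_s^{-1}.
\]
Integration gives our basic identity: for $r\geq L$,
\begin{equation}\label{duhamel}
\Delta_r=\cT_{r,L}\Delta_L+2\int_L^r\cT_{r,s}(\Delta_s^2)\,\frac{\mathrm ds}s .
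\end{equation}
A constant drift $w\in\R^d$ corresponds to the odd convolution kernel
\[
J_r(w)=r^2Q_r(w\cdot\nabla)Q_r .
\]
It has drift $r^2w$ and second moment zero, and $\cT_{r,s}J_s(w)=J_r(w)$.

\subsection{A short reading guide}
Section~\ref{sec:est} turns estimates on kernels into estimates on paths, and
Section~\ref{sec:traps} bounds traps. In Section~\ref{sec:good} we
solve~\eqref{duhamel} on environments without bad balls at an initial scale $L$.
This leads to an alternative between a diffusive and a drifted case.
Sections~\ref{sec:two} and~\ref{sec:bad} complete the induction step in the
diffusive case; the first of them is needed only for $d=2$.
Section~\ref{sec:drift} derives $(T')$ in the drifted case. The main results are
proved in Section~\ref{sec:proofs}. The appendix contains a concentration
estimate.

\section{Some important estimates}\label{sec:est}

\subsection{Tails of the coarse grained kernels}

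\begin{lemma}\label{lem:heat}
For $\Sigma,\Sigma'\in\cS$, $u>0$, $r\geq1$ and $j\geq0$,
\begin{gather}
|\nabla^jH_u(x)|\leq C_j(1+u)^{-(d+j)/2}
\exp\bigl(-c\min\{|x|,|x|^2/u\}\bigr),\label{heat}\\
\sum_x\bigl(Q_r(x)+r|\nabla^1Q_r(x)|\bigr)\ee^{c|x|/r}\leq C,\qquad
\|Q_r^\Sigma-Q_r^{\Sigma'}\|\leq C|\Sigma-\Sigma'|.\label{Q}
\end{gather}
In particular, $\|J_r(w)\|\leq Cr|w|$.
\end{lemma}

\begin{proof}
The Fourier transform of $H_u$ is $\ee^{-uq(k)}$, where
$\operatorname{Re}q(k+i\theta)\geq c|k|^2-C|\theta|^2$ for $k\in[-\pi,\pi]^d$
and $|\theta|\leq1$. In the inversion formula, shift the contour by $i\theta$,
where $\theta$ is parallel to $x$ and $|\theta|$ is a small multiple of
$\min\{1,|x|/u\}$. Each difference contributes a factor $C(|k|+|\theta|)$. This
gives~\eqref{heat}, and integration over $u$ gives the first part of~\eqref{Q}.
The two generators differ by second differences with coefficients
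$O(|\Sigma-\Sigma'|)$. So the second part follows from the first and the
resolvent identity.
\end{proof}

\begin{lemma}\label{lem:tail}
Let $r$ be large, $t\leq r$ and $\Sigma\in\cS$. Assume that
$\|(\Pi_r-Q_r)U_t\|\leq1/10$ or $\|(\Ph_r-Q_r)U_t\|\leq1/10$. Then for all $x$
and $n$,
\[
\Prw_{x,\omega}\Bigl(\sup_{u\leq T_r}|Y_u-x|>nr\Bigr)\leq C\ee^{-cn}.
\]
The reference walk satisfies the same bound.
\end{lemma}

\begin{proof}
By~\eqref{Q}, either assumption gives
$\Prw_{x,\omega}(|Y_{T_r}-x|>C_0r)\leq1/5$ for all $x$ and a suitable $C_0$. Let
$p$ be the probability of leaving $V_{2C_0r}(x)$ before $T_r$. The strong Markov
property and the lack of memory of $T_r$ give $4p/5\leq1/5$. Thus $p\leq1/4$,
and we iterate. The argument applies also to the reference walk.
\end{proof}

\subsection{Comparison with Brownian motion}
Write $\ell=\ell(s)$. Suppose that
$\|(\Ph_s-Q^\Sigma_s)U_\sigma(x,\cdot)\|_1\leq\zeta$ for some $\sigma\leq s$ and
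$\zeta\geq\eta(s)$. Then
\begin{equation}\label{moments}
s^{-1}|m_{\Ph_s}(x)|+|s^{-2}M_{\Ph_s}(x)-\Sigma|
+\Prw_{x,\omega}(\text{the step is cut})\leq C\ell^2\zeta .
\end{equation}
Indeed, $U_\sigma$ does not change the first two moments of a signed measure of
mass zero. The measure $\Ph_sU_\sigma(x,\cdot)$ lives on $V_{2\ell s}(x)$, and
the part of $Q_sU_\sigma(x,\cdot)$ outside $V_{\ell s/2}(x)$ contributes
$O(\ee^{-c\ell})$.

We call $x$ \emph{$(s,\Sigma)$-fair} if the assumption holds with
$\zeta=\ell^{-10}$. An $s$-good point is $(s,\Sigma(s))$-fair. For large $t$,
define $s(t)$ by $t=\ell(s(t))^2s(t)$.

\begin{lemma}\label{lem:bm}
Let $t_n\to\infty$, $s_n=s(t_n)$ and $\Sigma_n\to\Sigma$ in $\cS$. Assume that
in the environment $\omega_n$, all points of $V_{\ell(s_n)t_n}$ are
$(s_n,\Sigma_n)$-fair. Then under $\Prw_{0,\omega_n}$, the process
$(t_n^{-1}Y_{t_n^2u})_{u\geq0}$ converges in law to Brownian motion with
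covariance $\Sigma$.
\end{lemma}

\begin{proof}
Drop the index $n$ and note that $t^2/s^2=\ell^4$. Run the $\Ph_s$-chain for
$O(\ell^4)$ steps, stopping it outside $V_{\ell t}$. By~\eqref{moments}, the
accumulated drift is $o(t)$ and each step has conditional covariance
$s^2(\Sigma+o(1))$. During one step, $Y$ moves by at most $\ell s+1=o(t)$. By
Doob's inequality, the chain stays in $V_{\ell t}$ with probability $1-o(1)$. So
the martingale functional central limit theorem applies to the chain. With
probability $1-o(1)$ no step is cut. The durations of the steps are then the
i.i.d.\ exponential times, and the law of large numbers identifies the time
change.
\end{proof}

Put $\tau=\tau_{V_t(x)}$ and $Z=(Y_\tau-x)/t$. We call $x$ \emph{$t$-regular} if
\begin{itemize}
\item[(R1)] $\Prw_{x,\omega}(Z\cdot e\geq1/2)\geq c_0$ for all unit vectors
$e\in\R^d$;
\item[(R2)] for all $y\in\R^d$ with $2\leq|y|\leq4$, we have
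$\Erw_{x,\omega}|y+Z|^{1/4}\geq|y|^{1/4}$, and if $d\geq3$ also
$\Erw_{x,\omega}|y+Z|^{-1/2}\leq|y|^{-1/2}$;
\item[(R3)] $\Prw_{x,\omega}(\tau\leq t^2)\geq c_0$.
\end{itemize}
We have
\[
\tr(\Sigma D^2|y|^\alpha)
=\alpha|y|^{\alpha-2}\bigl(\tr\Sigma-(2-\alpha)\,y\cdot\Sigma y/|y|^2\bigr).
\]
For $\Sigma\in\cS$ this is positive if $\alpha=1/4$, and negative if
$\alpha=-1/2$ and $d\geq3$. We can therefore fix $c_0>0$ such that Brownian
motion with any covariance in $\cS$ satisfies (R1)--(R3) with a uniform margin.
Lemma~\ref{lem:bm} and the compactness of $\cS$ now give the following.

\begin{corollary}\label{cor:reg}
Let $t$ be large and $s=s(t)$. If for some $\Sigma\in\cS$ all points of
$V_{\ell(s)t}(x)$ are $(s,\Sigma)$-fair, then $x$ is $t$-regular.
\end{corollary}

\subsection{Escape probabilities}

\begin{lemma}\label{lem:escape}
Let $\rho$ be large, $R\geq4\rho$ and $z\in\Z^d$. Assume that every $x$ with
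$2\rho\leq|x-z|\leq R$ is $t(x)$-regular, where
$t(x)\in\{\rho,2\rho,4\rho,\dots\}$ is determined by $2t(x)\leq|x-z|<4t(x)$.
Then from any point outside $V_{3\rho}(z)$, the walk leaves $V_R(z)$ before
hitting $V_{\rho/2}(z)$ with probability at least $c(\rho/R)^{1/4}$.
\end{lemma}

\begin{proof}
Consider the chain which moves from $x$ to the exit point of $V_{t(x)}(x)$,
until it leaves the annulus. Up to that time, $Y$ avoids $V_{\rho/2}(z)$. By
(R2), $|\cdot-z|^{1/4}$ is a submartingale along the chain. If $p$ is the
probability of leaving the annulus outwards, optional stopping gives
$(3\rho)^{1/4}\leq(2\rho)^{1/4}+p(2R)^{1/4}$.
\end{proof}

\subsection{The initial scales}\label{sec:init}
For simple random walk, $\Pi_r=Q_r^{I/d}$ and $\Gamma(r)=0$. By
Lemmata~\ref{lem:heat} and~\ref{lem:tail}, both $|\Sigma(r)-I/d|$ and the left
side of~\eqref{G1} are then $O(\ee^{-c\ell(r)})$. The left side of~\eqref{G2} is
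$O(\eta(r)^8)$. Under $\mathbf{A0}(\e)$, a coupling of the jumps shows that
$\Ph_r$ differs from its simple random walk value by at most $C\e r^2$ in norm.

Given $L_0$, we can thus fix $\e_0$ such that $\cond(L_0^3)$ holds and, for
$L_0\leq r\leq L_0^3$, every point is $r$-good in every environment allowed by
$\mathbf{A0}(\e_0)$. This proves Proposition~\ref{prop:main}~(i).

\emph{In Sections~\ref{sec:traps}--\ref{sec:drift} we assume
$\mathbf{A0}(\e_0)$ and $\cond(L_1)$ for some $L_1\geq L_0^3$.}

\section{Traps}\label{sec:traps}
By Corollary~\ref{cor:reg} and (C2), for $L_0^{3/2}\leq t\leq L_1$,
\begin{equation}\label{q}
\pP(\text{some point of $V_t$ is not $t$-regular})\leq q,
\end{equation}
where $q=\sup_{s\geq L_0}C\ell(s)^{3d}K(s)^{-100d}$ tends to zero as
$L_0\to\infty$. For $t\leq L_0^2$ the probability vanishes. Nothing else about
the induction hypothesis is used in this section.

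We measure the cost of steering and the depth of traps by
\begin{align*}
\kappa_t(z)&=\max_{y\in V_t(z)}\ \sup_{|e|=1}\
-\log\Prw_{y,\omega}\bigl((Y_{\tau_{V_t(y)}}-y)\cdot e\geq t/2\bigr),\\
\Theta_t(z)&=t^{-2}\max_x\Erw_{x,\omega}
\bigl[\text{time spent in $V_t(z)$ before leaving $V_{20t}(z)$}\bigr].
\end{align*}
We refer to the event in the first line as a \emph{$t$-move in direction $e$}.

\begin{lemma}\label{lem:cost}
Fix $\theta\geq1$. If $L_0$ is large in terms of $\theta$, then
$\pE[\ee^{\theta\kappa_t(0)}]\leq c_0^{-\theta}+1$ for
$L_0^{3/2}\leq t\leq L_1$.
\end{lemma}

\begin{proof}
If $|y-z|\geq4t$, a $t$-move from $y$ in the direction of $z$ decreases the
squared distance to $z$ by at least $t|y-z|-(t+1)^2\geq2t^2$. So at most five
such moves bring the distance from $5t$ down to $4t$.

Consider a curve made of a line segment and at most half a circle of radius
$\geq t$. Mark points on it at arclength spacing $t$, and aim at them one after
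the other. In this way, a walk starting within $4t$ of one end follows the curve
within distance $7t$, and arrives within $4t$ of the other end, with probability
at least $\exp(-C\sum\kappa_t(z))$. Here the sum runs over the $z\in\G_t$ within
$6t$ of the curve. We call such a sum the \emph{cost} of the curve, and we use
the same word for other sets.

Let $\lambda$ be a large constant and
$S=\sum_{z\in\G_t\cap V_{4\lambda t}}\kappa_t(z)$. Fix $y\in V_{\lambda t}$ and a
unit vector $e$. Among the spheres around $y$ with radii in
$[\lambda t/4,\lambda t/2]$, there are $c\lambda$ at mutual distance more than
$12t$. One of them has cost at most $CS/\lambda$. As $d\geq2$, the same is true
of the segments $\{y+ue':\lambda t/4\leq u\leq2\lambda t\}$, where $e'$ is a unit
vector with $|e'-e|\leq1/10$.

Let the walk run freely from $y$ until it crosses the chosen sphere. Then steer
it along a great circle to the chosen segment, and outwards along the segment.
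This produces a $\lambda t$-move in direction $e$. Hence
\[
\kappa_{\lambda t}(0)\leq CS/\lambda .
\]
The $C\lambda^d$ terms of $S$ split into $C$ families of independent variables.
For $\lambda$ large, H\"older's inequality gives
$\pE[\ee^{2\theta\kappa_{\lambda t}(0)}]\leq
\pE[\ee^{\theta\kappa_t(0)}]^{C\lambda^d}$. By (R1),~\eqref{q} and
Cauchy--Schwarz,
\[
\pE[\ee^{\theta\kappa_{\lambda t}(0)}]\leq
c_0^{-\theta}+q^{1/2}\,\pE[\ee^{\theta\kappa_t(0)}]^{C\lambda^d}.
\]
For small $q$, the claimed bound passes from $t$ to $\lambda t$. It holds for
$t\leq L_0^2$ by (R1).
\end{proof}

\begin{lemma}\label{lem:trap}
Let $k=1000d$. Then $\|\Theta_t(0)\|_{(k)}\leq C$ for
$L_0^{3/2}\leq t\leq L_1/100$.
\end{lemma}

\begin{proof}
If all points of $V_{20t}(z)$ are $40t$-regular, (R3) gives
$\Theta_t(z)\leq C_1=1600/c_0$. Thus $\pP(\Theta_t(z)>C_1)\leq q$, and
$\Theta_t(z)\leq C_1$ surely if $40t\leq L_0^2$.

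The time spent in a ball is not independent of the probability of returning to
it, so we use a mixed norm. Let $\cF_{t,z}$ be generated by the environment
outside $V_{2t}(z)$, and put
\[
a_t=\bigl\|\pE[\Theta_t(0)^k\mid\cF_{t,0}]^{1/k}\bigr\|_{(2k)}
\ \geq\ \|\Theta_t(0)\|_{(k)} .
\]
Let $\lambda$ be a large constant with $\lambda t\leq L_1/100$. Let $p(z)$ be the
smallest probability, over starting points outside $V_{20t}(z)$, of leaving
$V_{22\lambda t}(z)$ before hitting $V_{2t}(z)$. It is $\cF_{t,z}$-measurable.

By Lemma~\ref{lem:escape} with $\rho=4t$, the event
$B_z=\{p(z)<c\lambda^{-1/4}\}$ has probability at most $C_\lambda q$. In every
environment, $44\lambda$ outward $t$-moves suffice for an escape. Hence
Lemma~\ref{lem:cost}, with $\theta$ large in terms of $\lambda$, gives
$\|1/p(z)\|_{(4k)}\leq C_\lambda$. Therefore
\begin{equation}\label{rare}
\|1_{B_z}/p(z)\|_{(2k)}\leq C_\lambda q^{1/(4k)}.
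\end{equation}

Let $z$ range over $\G_t\cap V_{(\lambda+1)t}$. Before leaving
$V_{20\lambda t}$, the walk makes on average at most $1/p(z)$ trips from
$V_t(z)$ to the complement of $V_{20t}(z)$. Consequently
\begin{equation}\label{traprec}
\Theta_{\lambda t}(0)\leq\lambda^{-2}\sum_z\frac{\Theta_t(z)}{p(z)}
\leq C\lambda^{-7/4}\sum_z\Theta_t(z)+\sum_z\frac{1_{B_z}\Theta_t(z)}{p(z)} .
\end{equation}
Put $\cF'=\cF_{\lambda t,0}$. All the balls $V_{20t}(z)$ lie in
$V_{2\lambda t}$, so the first sum on the right is independent of $\cF'$. It
splits into $C$ sums of independent terms. Rosenthal's inequality bounds its
$L^k$-norm by
\[
C\lambda^d\,\pE[\Theta_t(0)]+C\lambda^{d/k}a_t
\leq C\lambda^d(C_1+q^{1/2}a_t)+C\lambda^{d/k}a_t .
\]
For the second sum, note that $\cF'\subset\cF_{t,z}$, and that
$\pE[\Theta_t(z)^k\mid\cF_{t,z}]$ is independent of $\cF'$. Conditioning first on
$\cF_{t,z}$ and then applying Cauchy--Schwarz, we get
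\[
\pE\bigl[1_{B_z}p(z)^{-k}\Theta_t(z)^k\mid\cF'\bigr]
\leq\pE\bigl[1_{B_z}p(z)^{-2k}\mid\cF'\bigr]^{1/2}a_t^k .
\]
Now take the mixed norm in~\eqref{traprec} and use~\eqref{rare}. This yields
\[
a_{\lambda t}\leq C_\lambda+
\bigl(C\lambda^{-7/4+d/k}+C_\lambda q^{1/(4k)}\bigr)a_t .
\]
Choose first $\lambda$ and then $L_0$ so that the bracket is at most $1/2$. The
lemma follows by induction.
\end{proof}

\section{Estimates on good environments}\label{sec:good}

\subsection{The setting}
We fix $\bar r\in(L_1,2L_1]$ and aim to verify (C1)--(C3) at scale $\bar r$.
Define $L$ by $\bar r=2K(L)L$. Until the end of Section~\ref{sec:drift}, we write
\[
\eta=\eta(L),\quad\ell=\ell(L),\quad K=K(L),\quad\sigma=\sigma(L),\quad
\Sigma=\Sigma(L),\quad\delta=\eta^{19/20}.
\]
The reference walk has covariance $\Sigma$. Note that $L\geq L_0^2$ and
$KL\leq L_1$. The scales $s,r$ below lie in $[L,K^3L]$, where
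$\ell\leq\ell(s)\leq2\ell$.

We write $A\prec B$ if $|A|\leq\ell^CB$. Thus $\log K\prec1$, while $\ell^C$ is
smaller than any fixed positive power of $1/\eta$. A quantity is
\emph{negligible} if its size is at most $\ee^{-c\ell}$. It stays so after
multiplication by $K^C$.

\subsubsection{Periodic environments}
In Sections~\ref{sec:good}--\ref{sec:bad} the environment is i.i.d.\ on a cube of
side $N=\lceil K^4L\rceil$ and is extended periodically to $\Z^d$. This does not
change the law of anything determined by the environment in a ball of radius less
than $N/2$. In particular, it does not affect (C1)--(C3) at our scales. Let $\cG$
be the event that all points are $L$-good. By (C2),
\begin{equation}\label{PG}
\pP(\cG^c)\leq CK^{-96d}.
\end{equation}

\subsubsection{A norm}
Put $\osc_t f=\sup_{|x-y|\leq t}|f(x)-f(y)|$ and
\[
\|f\|_*=\|f\|_\infty+\eta^{-1}\osc_\sigma f .
\]
For a kernel, $\|F\|_*$ is the corresponding operator norm. It is
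submultiplicative and at most $3\eta^{-1}\|F\|$. For convolution kernels it is at
most $\|F\|$. If $t\geq L/2$, then $\|U_tf\|_*$ and $\|H_{t^2}f\|_*$ are at most
$C\|f\|_\infty$. In particular, $\|FU_t\|\leq C\|F\|_*$, so Lemma~\ref{lem:tail}
applies at scale $s$ as soon as $\|\Delta_s\|_*$ is small.

On $\cG$, Lemma~\ref{lem:tail} shows that $\|\Pi_L-\Ph_L\|$ is negligible. Since
$\|f-U_\sigma f\|_\infty\leq\eta\|f\|_*$, we obtain from~\eqref{G1},~\eqref{G2}
and~\eqref{Q} that
\begin{equation}\label{start}
\|\Delta_L\|_*\leq C\eta,\qquad\|\Pi_Lf\|_*\leq2\|f\|_\infty\qquad\text{on }\cG .
\end{equation}

\subsubsection{Localization}
All random fields and kernels below are covariant under lattice shifts. A field
is \emph{$s$-local} if its value at $x$ depends only on the environment in
$V_{C\ell s}(x)$. A kernel $F$ is \emph{$s$-local} if this is true of
$F(x,\cdot)$, and $F(x,\cdot)$ is supported in that ball.

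The kernels that we meet at scale $s$ are sums of boundedly many products of
$\Pi_s$, $Q_s$, $J_s(w)$ and a bounded $L$-local kernel. The coefficients and
$s|w|$ are at most $K^C$. For such $F$, we form an $s$-local kernel $\hat F$ by
substituting $\Ph_s$, $\hat Q_s$ and
$\hat J_s(w)(x,y)=J_s(w)(x,y)1_{\{|y-x|\leq\ell s\}}$. If Lemma~\ref{lem:tail}
applies at scale $s$, or if $F$ does not involve $\Pi_s$, then
\[
\sup_x\sum_y|F-\hat F|(x,y)\,(1+|y-x|/s)^2\quad\text{is negligible.}
\]
Since $\|\cT_{r,s}F\|\leq K^6\|F\|$, we may then exchange $F$ and $\hat F$ in all
our estimates.

Let $F$ be $s$-local with $F1=0$. Then
\begin{equation}\label{lip}
|F\psi(x)|\leq C\ell s\,\|F\|_*\operatorname{Lip}\bigl(\psi|_{V_{C\ell s}(x)}\bigr).
\end{equation}
To see this, extend $\psi-\psi(x)$ from the ball to $\Z^d$ without increasing its
supremum or its Lipschitz constant. In particular,
\begin{equation}\label{mM}
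|m_F|\leq C\ell s\|F\|_*,\qquad M_F\prec s^2\|F\|_* .
\end{equation}
Now apply~\eqref{lip} to $H_uf$ minus its discrete Taylor polynomial at $x$. With
\eqref{heat} we get, for $u\geq s^2/2$,
\begin{align}
\|FH_u-m_F\cdot\nabla H_u\|&\prec\|F\|_*\,s^2u^{-1},\label{taylor1}\\
\Bigl\|FH_u-m_F\cdot\nabla H_u-\tfrac12\sum_{i,j}(M_F)_{ij}\nabla_i\nabla_jH_u\Bigr\|
&\prec\|F\|_*\,s^3u^{-3/2}.\label{taylor2}
\end{align}

\subsection{The linearized equation}
For a periodic field $\xi$ and $L\leq n\leq N/2$, let
\[
[\xi]_n=n^{-d}\max_I\Bigl|\sum_{x\in I}\xi(x)\Bigr|,
\]
where $I$ runs over the lattice boxes with all sides at most $n$. The next lemma
is proved in the appendix.

\begin{lemma}\label{lem:box}
Let $\xi$ be real-valued, and let $s\leq n\leq N/2$.
\begin{enumerate}
\item For $n^2/2\leq u\leq n^2$ and $j=1,2$, we have
$\|H_u\,\xi\,\nabla^jH_u\|\leq Cn^{-j}[\xi]_n$.
\item If $\xi$ is $s$-local, centered and bounded by one, then
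$\|[\xi]_n\|_{(\ell)}\prec(s/n)^{d/2}$.
\item If in addition $d=2$ and $\nu^2=\sum_{|x|<N/2}\pE[\xi(0)\xi(x)]$, then
$\|[\xi]_n\|_{(\ell)}\prec\nu/n+(s/n)^{6/5}$.
\end{enumerate}
\end{lemma}

It implies that, apart from a deterministic drift, $\cT_{r,s}$ enlarges a local
kernel by at most a power of $\ell$. This is where $d\geq2$ enters the expansion.

\begin{lemma}\label{lem:linear}
Let $F$ be $s$-local with $F1=0$, and let $\zeta>0$. Put
$\xi=m_F1_{\{|m_F|\leq\ell^2\zeta s\}}$ and $w=s^{-2}\pE[\xi(0)]$, so that
$s|w|\prec\zeta$. There is a random variable $Z$ with $\|Z\|_{(\ell)}\prec\zeta$
such that on the event $\{\|F\|_*\leq\zeta\}$,
\[
\sup_{s\leq r\leq K^3L}\|\cT_{r,s}F-J_r(w)\|_*\leq Z .
\]
\end{lemma}

\begin{proof}
On this event, $\xi=m_F$ by~\eqref{mM}. With $a=s^2/r^2$,
\begin{equation}\label{Tsplit}
\cT_{r,s}F=a^{-1}Q_rFQ_r+\bigl(aF+(1-a)(Q_rF+FQ_r)+(a-2)Q_rFQ_r\bigr).
\end{equation}
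The bracket has norm at most $4\zeta$. With $G=s^{-2}F-w\cdot\nabla$,
\begin{equation}\label{double}
a^{-1}Q_rFQ_r-J_r(w)=r^{-2}\int_0^\infty\!\!\int_0^\infty
\ee^{-(u+u')/r^2}H_uGH_{u'}\dt u\dt u' .
\end{equation}
By the semigroup property,
$\|H_uGH_{u'}\|_*\leq\|H_{u\wedge u'}GH_{u\wedge u'}\|_*$. So the norm
of~\eqref{double} is at most
\[
2\int_0^\infty\ee^{-u/r^2}\|H_uGH_u\|_*\dt u .
\]
For $u\leq s^2$ and for $u\geq N^2/4$ we use
$\|H_uGH_u\|_*\leq s^{-2}\zeta+C|w|u^{-1/2}$. These ranges contribute
$\prec\zeta$, since $N/r\geq K$. For the remaining $u=n^2$, \eqref{taylor1} and
Lemma~\ref{lem:box}~(i) give
\[
\|H_uGH_u\|_*\leq C\|H_{u/2}GH_{u/2}\|
\prec s^{-2}n^{-1}[\xi-\pE\xi]_n+\zeta n^{-2}.
\]
We can therefore take
$Z=\ell^C\bigl(\zeta+s^{-2}\int_s^{N/2}[\xi-\pE\xi]_n\dt n\bigr)$. By
Lemma~\ref{lem:box}~(ii), $\|[\xi-\pE\xi]_n\|_{(\ell)}\prec\zeta s^2/n$.
Minkowski's inequality finishes the proof.
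\end{proof}

By Markov's inequality, $\|Z\|_{(\ell)}\prec\zeta$ implies $Z\prec\zeta$ outside
an event of probability $\ee^{-\ell}$. If the lemma is applied to a family
$(F_s)$, the same is true of $\int Z_s\dt s/s$.

\subsection{The nonlinear equation}
Let
\[
w_0=L^{-2}\pE[m_{\Ph_L}(0)],\qquad W=\hat\Delta_L-\hat J_L(w_0),\qquad
\Delta^{(1)}_r=\cT_{r,L}W .
\]
By~\eqref{moments} and (C2), $L|w_0|\leq C\ell^2\eta$. The kernel $W$ is
$L$-local, with $W1=0$ and $\|W\|\leq3$. On $\cG$ we have
$\|W\|_*\leq\ell^3\eta$. By the choice of $w_0$ and $\Sigma$,
\begin{equation}\label{centered}
L^{-1}\pE[m_W]\quad\text{and}\quad L^{-2}\pE[M_W]\quad\text{are negligible.}
\end{equation}

\begin{lemma}\label{lem:alt}
There is an event $\cE\subset\cG$, with $\pP(\cG\setminus\cE)$ negligible, such
that one of the following holds.
\begin{itemize}
\item \emph{The drifted case.} There are a deterministic $r\in[L,K^3L]$ and a
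deterministic unit vector $e\in\R^d$ such that on $\cE$,
$|m_{\Ph_r}(x)-\delta re|\leq\delta r/4$ for all $x$.
\item \emph{The diffusive case.} For all $r\in[L,K^2L]$ we have
$|\Sigma(r)-\Sigma|\prec\delta^2$, and on $\cE$,
\begin{equation}\label{first}
\|\Delta_r\|_*\prec\delta,\qquad\|\Delta_r-\Delta_r^{(1)}\|_*\prec\delta^2 .
\end{equation}
\end{itemize}
\end{lemma}

\begin{proof}
Apply Lemma~\ref{lem:linear} to $W$ with $\zeta=\ell^3\eta$. The truncation has
no effect on $\cG$. So by~\eqref{PG} and~\eqref{centered}, the resulting vector
has length at most $K^{-10}/L$. Hence $\|\Delta^{(1)}_r\|_*\prec\eta$ for all
$r\leq K^3L$, on $\cG$ minus an event of negligible probability.

Next apply the lemma to $\hat\Delta_s^2$ with $\zeta=\ell^3\delta^2$. We obtain
vectors $w_s$ with $s|w_s|\prec\delta^2$, and variables $Z_s$. After removing
another event of negligible probability, we have
$\int_L^{K^3L}Z_s\dt s/s\prec\delta^2$. This defines $\cE$. Put
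\[
w(r)=w_0+2\int_L^rw_s\,\frac{\mathrm ds}s .
\]
Let $r_*$ be the first $r\in[L,K^3L]$ with $r|w(r)|=\delta$, and $r_*=K^3L$ if
there is none.

Fix an environment in $\cE$ and $r\leq r_*$. Suppose that
$\|\Delta_s\|_*\leq\ell\delta$ for all $s\in[L,r]$. Then
$\|\hat\Delta_s^2\|_*\leq\ell^3\delta^2$, and~\eqref{duhamel} gives
\begin{equation}\label{boot}
\|\Delta_r-J_r(w(r))-\Delta^{(1)}_r\|_*\prec\delta^2 .
\end{equation}
This implies $\|\Delta_r\|_*\leq C\delta<\ell\delta$. By~\eqref{start} and
continuity in $r$, we conclude that~\eqref{boot} holds for all $r\leq r_*$.

If $r_*|w(r_*)|=\delta$, then~\eqref{boot} and~\eqref{mM} give
$|m_{\Ph_{r_*}}-r_*^2w(r_*)|\prec\eta r_*$. This is the drifted case.

Otherwise $|w(K^3L)|\leq\delta/(K^3L)$. Integrating backwards from $K^3L$, we
find $r|w(r)|\prec\delta/K+\delta^2\prec\delta^2$ for $r\leq K^2L$. This
proves~\eqref{first}. Finally,
$r^{-2}\pE[M_{\Delta_r^{(1)}}]=L^{-2}\pE[M_W]$ is negligible. So up to a
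negligible error, $\Sigma(r)-\Sigma$ is the expectation of $r^{-2}M_F(0)$, where
$F=\hat\Delta_r-\hat\Delta^{(1)}_r$. This variable is $\prec\delta^2$ on $\cE$
and at most $K^5$ elsewhere.
\end{proof}

We shall remove from $\cE$ two more events of negligible probability, without
changing the notation. Throughout,
\begin{equation}\label{PE}
\pP(\cE^c)\leq K^{-95d}.
\end{equation}
\emph{Until the end of Section~\ref{sec:bad} we are in the diffusive case.}

\subsection{Estimates at the new scale}
Write $\bar\sigma=\sigma(\bar r)$. We have $\bar\sigma\geq K^{1/2}L$ and
$\eta^{6/5}\leq\eta(\bar r)\leq\eta$. For $d=2$ we even have
$\eta(\bar r)\geq\eta/2$.

\begin{lemma}\label{lem:contract}
We can choose $\cE$ such that
$\|\Delta_{\bar r}U_{\bar\sigma}\|\leq\eta(\bar r)/4$ on $\cE$.
\end{lemma}

\begin{proof}
By~\eqref{first} it suffices to bound
$\Delta^{(1)}_{\bar r}U_{\bar\sigma}=\cT_{\bar r,L}(WU_{\bar\sigma})$. Since
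$W1=0$, we have $\|WU_{\bar\sigma}\|\prec L/\bar\sigma\leq K^{-1/2}$. We
use~\eqref{Tsplit}, and~\eqref{double} with $w=0$. The region
$u\wedge u'\leq K^{2/5}L^2$ contributes at most
$2K^{2/5}\|WU_{\bar\sigma}\|$. In the rest, we drop $U_{\bar\sigma}$ and
apply~\eqref{taylor2} and Lemma~\ref{lem:box}~(i). On $\cG$ this gives
\[
\|\Delta^{(1)}_{\bar r}U_{\bar\sigma}\|\prec K^{-1/10}
+L^{-2}\int_{K^{1/5}L}^{N/2}\bigl([m_W]_n+n^{-1}[M_W]_n+L^3n^{-2}\bigr)\dt n .
\]
By~\eqref{centered} and Lemma~\ref{lem:box}, $\|[M_W]_n\|_{(\ell)}\prec L^3/n$
and
\[
\|[m_W]_n\|_{(\ell)}\prec L(L/n)^{6/5}+1_{\{d=2\}}L^2|\Gamma(L)|^{1/2}/n .
\]
For $d=2$, (C3) gives $|\Gamma(L)|^{1/2}\leq C(\log L)^{-1/2}=C\eta^{10/9}$. So on
$\cG$, outside an event of negligible probability,
\[
\|\Delta^{(1)}_{\bar r}U_{\bar\sigma}\|\prec K^{-1/25}+1_{\{d=2\}}\eta^{10/9}.
\]
Both this bound and $\delta^2$ are smaller than $\eta(\bar r)$ by a positive
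power of $\eta$.
\end{proof}

\begin{lemma}\label{lem:holder}
On $\cE$, for all $t\geq L$ and $\|f\|_\infty\leq1$,
\[
\osc_t\Pi_{\bar r}f\leq2\delta^{-1}(t/\bar r)^{1/2}.
\]
\end{lemma}

\begin{proof}
Put $\psi=\Pi_{\bar r}f$ and $O(t)=\osc_t\psi$. Let $L\leq s\leq\bar r$. Chaining
gives $O(ns)\leq CnO(s)$ for $n\geq1$. By~\eqref{resolvent},
\[
\|\psi-Q_s\psi-\Delta_s\psi\|_\infty\leq2s^2/\bar r^2 .
\]
By~\eqref{Q}, $\osc_{\delta s}Q_s\psi\leq C\delta O(s)$. Again
by~\eqref{resolvent}, $\Delta_s\psi$ differs from $\Delta_s\Pi_L\psi$ by at most
$4L^2/\bar r^2$. The kernel $\Delta_s\Pi_L$ annihilates constants and has
negligible variation beyond distance $C\ell s$. By~\eqref{start}
and~\eqref{first}, $\|\Delta_s\Pi_L\|\prec\delta$. Altogether,
\[
O(\delta s)\leq\ell^C\bigl(\delta O(s)+s^2/\bar r^2\bigr).
\]
Starting from $O(\delta\bar r)\leq2$, induction gives
$O(\delta^{j+1}\bar r)\leq2\delta^{j/2}$ as long as $\delta^j\bar r\geq L$. For
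$t\leq\delta\bar r$, choose $j$ with
$\delta^{j+2}\bar r<t\leq\delta^{j+1}\bar r$. For larger $t$ the claim is trivial.
\end{proof}

\section{The marginal dimension}\label{sec:two}
In this section $d=2$. The bound $|\Sigma(r)-\Sigma|\prec\delta^2$ is then not
summable over scales, and Lemma~\ref{lem:contract} relied on (C3). Both points
are settled by the next lemma.

\begin{lemma}\label{lem:flow}
For $KL\leq r\leq\bar r$ we have $|\Sigma(\bar r)-\Sigma(r)|\prec\delta^3$.
Moreover,
\[
\gamma(\bar r)\leq\gamma(KL)-\tfrac12(\log2)\,\gamma(KL)^2+\ell^C\delta^5 .
\]
\end{lemma}

Throughout the section, $L\leq s,r\leq\bar r$. A dot denotes $r\partial_r$, and
$\langle\cdot\rangle$ is the spatial average over a period. We abbreviate
$\Gamma=\Gamma(L)$ and $D=D(\Sigma)$.

\subsection{Higher order expansion}
With $a=L^2/r^2$, put $\Lambda_r=(a^{-1}-1)S_{r,L}$. The Fourier symbol of
$\Lambda_r$ is $(1-a)(1+L^2q)/(a+L^2q)$, where $q$ is as in the proof of
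Lemma~\ref{lem:heat}. From this one checks that $\Lambda_L=0$ and
$\dot\Lambda_r=2a^{-1}S_{r,L}^2$. Consequently, for any kernels $F,F'$,
\begin{equation}\label{product}
2(\cT_{r,L}F)(\cT_{r,L}F')=\cT_{r,L}(F\dot\Lambda_rF').
\end{equation}

By~\eqref{first}, $F_s=\Delta_s^2-(\Delta_s^{(1)})^2$ satisfies
$\|F_s\|_*\prec\delta^3$ on $\cE$. Apply Lemma~\ref{lem:linear} to $\hat F_s$,
shrink $\cE$ accordingly, and use~\eqref{duhamel} and~\eqref{product}. We obtain
deterministic vectors $w'(r)$ with $L|w'(r)|\leq1$ such that
\[
\Delta^{(2)}_r=\cT_{r,L}(W\Lambda_rW)+J_r(w'(r))
\]
satisfies, on $\cE$,
\begin{equation}\label{second}
\|\Delta_r-\Delta_r^{(1)}-\Delta_r^{(2)}\|_*\prec\delta^3,\qquad
\|\Delta_r^{(2)}\|_*\prec\delta^2 .
\end{equation}
The second bound follows from the first and~\eqref{first}.

In every environment, the localized kernels in this subsection have norm at most
$K^{20}$. As $\pP(\cE^c)\leq K^{-190}$, the event $\cE^c$ contributes less than
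$1/K$ to the expectations and standard deviations below. Taking expected second
moments in~\eqref{second}, we get
\begin{equation}\label{Sigmaexp}
|\Sigma(r)-\Sigma-\Psi(r)|\prec\delta^3,\qquad\text{where }
\Psi(r)=L^{-2}\pE[M_{W\Lambda_rW}(0)].
\end{equation}

To expand $\Gamma(r)$, put $\cX_s(F)=Ns^{-2}\langle m_F\rangle$. By locality,
$\Gamma(r)$ is exactly the covariance matrix of $\cX_r(\Ph_r)$. For kernels with
$F1=0$ we use three facts.
\begin{itemize}
\item We have $m_{F'F}=F'm_F$.
\item We have $\cX_r(\cT_{r,s}F)=\cX_s(F)$, since $S_{r,s}$ is a symmetric
convolution kernel of mass one.
\item If $F$ is $s$-local and $\|F\|_*\leq\zeta$ on $\cE$, then $\cX_s(F)$ has
standard deviation $\prec\zeta+1/K$. Indeed, on $\cE$ the field $m_F$ equals its
truncation $\xi$ at level $\ell^2\zeta s$, and $\langle\xi\rangle$ has variance
$\prec\zeta^2s^4/N^2$ by locality.
\end{itemize}
Split
\[
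\Delta_s^2=(\Delta_s^{(1)})^2+
\bigl(\Delta_s^{(1)}\Delta_s^{(2)}+\Delta_s^{(2)}\Delta_s^{(1)}\bigr)+F_s' .
\]
On $\cE$, the three parts have norms $\prec\delta^2$, $\delta^3$ and $\delta^4$.
The term $J_s(w'(s))$ does not contribute to $\cX_s$ of the second part, because
its drift is constant and $\langle J_s(w)f\rangle=0$ for periodic $f$. Now apply
$\cX_r$ to~\eqref{duhamel} and use~\eqref{product}. We find
\[
\cX_r(\Ph_r)=\Xi_1+\Xi_2+\Xi_3+\Xi_4,\qquad
\Xi_j=NL^{-2}\bigl\langle(W\Lambda_r)^{j-1}m_W\bigr\rangle\quad(j=1,2,3).
\]
Here $\Xi_2$ and $\Xi_3$ are the integrals of the first and second parts. On
$\cE$, the remainder $\Xi_4$ equals $Nw_0+2\int_L^r\cX_s(F_s')\dt s/s$ up to a
negligible error. By the third fact and Minkowski's inequality, $\Xi_j$ has
standard deviation $\prec\delta^j$ for $j=1,\dots,4$. Also
$\Cov(\Xi_1,\Xi_1)=\Gamma$. Therefore
\begin{equation}\label{Gammaexp}
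|\Gamma(r)-\Gamma|\prec\delta^3,\qquad|\Gamma(r)-\Gamma-\Phi(r)|\prec\delta^5,
\end{equation}
where
\[
\Phi(r)=2\sym\Cov(\Xi_2+\Xi_3,\Xi_1)+\Cov(\Xi_2,\Xi_2).
\]

\subsection{The logarithmic terms}
The functions $\Psi$ and $\Phi$ depend on fine details of the law of $W$. Far
above scale $L$, their derivatives do not.

\begin{lemma}\label{lem:loop}
For $KL\leq r\leq\bar r$,
\[
\dot\Psi(r)\prec1/K,\qquad
\dot\Phi(r)-\bigl(\Gamma\tr(\Gamma D)-3\Gamma D\Gamma\bigr)\prec1/K .
\]
\end{lemma}

\begin{proof}
\emph{Step 1: kernel bounds.} Let $g=r^2Q_r=\int_0^\infty\ee^{-u/r^2}H_u\dt u$.
Then $\dot g=2r^{-2}\int_0^\infty u\,\ee^{-u/r^2}H_u\dt u$. By~\eqref{heat}, for
$j=1,2$,
\begin{equation}\label{g}
|\nabla^jg(y)|\leq\frac{C\ee^{-c|y|/r}}{(1+|y|)^j},\qquad
|\nabla^j\dot g(y)|\leq\frac{C\ee^{-c|y|/r}}{r(1+|y|)^{j-1}} .
\end{equation}
With $a=L^2/r^2\leq K^{-2}$, we have
\begin{align*}
\Lambda_r&=(1-a)+(1-a)^2L^{-2}g,\\
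\dot\Lambda_r&=2a+4a(1-a)L^{-2}g+(1-a)^2L^{-2}\dot g .
\end{align*}
Put $b=L^{-2}(m_W-\pE m_W)$. Then $b\prec1/L$, and the sum of
$\pE[b(0)\otimes b(x)]$ over a period is $\Gamma$. Define
\[
A=(W-\pE W)\Lambda_r,\quad B=(W-\pE W)\dot\Lambda_r,\quad
A_0=b\cdot\nabla g,\quad B_0=b\cdot\nabla\dot g .
\]
These kernels are centered and annihilate constants. Their rows at $x$ depend
only on the environment in $V_{C\ell L}(x)$.

For a kernel $F$ and $z\in\Z^2$, let
$F^\#(z)=\sup_{\omega,x}\sum_{y\in V_L(x+Lz)}|F(x,y)|$. From~\eqref{g} and $W1=0$
we get
\begin{align}
A^\#(z),\ A_0^\#(z)&\prec\frac{\ee^{-c|z|/K}}{1+|z|},&
B^\#(z),\ B_0^\#(z)&\prec\frac{\ee^{-c|z|/K}}K,\label{AB1}\\
(A-A_0)^\#(z)&\prec\frac{\ee^{-c|z|/K}}{(1+|z|)^2},&
(B-B_0)^\#(z)&\prec\frac{\ee^{-c|z|/K}}{K(1+|z|)}.\label{AB2}
\end{align}
For $|z|\leq C\ell$, the second line follows from the first. For larger $z$ it
follows from Taylor's formula. Since $\pE W$ has negligible drift, the kernels
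$(\pE W)\Lambda_r$ and $(\pE W)\dot\Lambda_r$ obey the respective bounds
in~\eqref{AB2}. We shall use repeatedly that
\begin{equation}\label{logsum}
K^{-1}\sum_{z\in\Z^2}(1+|z|)^{-2}\ee^{-c|z|/K}\prec1/K .
\end{equation}
Terms in which one of these kernels spans a distance $N/10$ are negligible.
Periodic copies can therefore be ignored.

\emph{Step 2: the covariance.} We have
\[
\dot\Psi=L^{-2}\sum_y\pE\bigl[W\dot\Lambda_r(0,y)
\bigl(M_W(y)+2\sym(y\otimes m_W(y))\bigr)\bigr].
\]
For $|y|>C\ell L$ the expectation factorizes, and these terms are negligible
by~\eqref{centered}. The other terms are $\prec1/K$ by Step~1.

\emph{Step 3: reduction to pairings.} We have
\[
\dot\Phi=2\sym\bigl(\Cov(\dot\Xi_2,\Xi_1)+\Cov(\dot\Xi_3,\Xi_1)
+\Cov(\dot\Xi_2,\Xi_2)\bigr).
\]
In each $\Xi_j$ we may replace $L^{-2}m_W$ by $b$. We may also center the
leftmost factor $W$, because $\langle(\pE W)f\rangle=0$. If we center the second
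factor $W$ of $\Xi_3$ as well, the three covariances become
\begin{equation}\label{three}
\begin{gathered}
\sum_x\pE[Bb(0)\otimes b(x)],\qquad
\sum_x\pE[(ABb+BAb)(0)\otimes b(x)],\\
\sum_x\Cov(Bb(0),Ab(x)),
\end{gathered}
\end{equation}
with $x$ running over a period.

Write out the matrix products and expand into joint cumulants. Each factor is
centered and is attached to a site, namely its row index or its argument. A
cumulant vanishes unless all its sites are within $C\ell L$ of each other. A
cumulant is a combination of expectations over independent copies of the
environment, so~\eqref{AB1} and~\eqref{AB2} can be used to bound it. In a
cumulant of order three or four, $B$ spans a distance at most $C\ell L$. All such
terms are therefore $\prec1/K$. This disposes of the first sum
in~\eqref{three}.

The terms we dropped by centering the second $W$ of $\Xi_3$ have three centered
factors, whose sites must again be close. Only the row index of $\pE W$ is free.
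The sum over it is bounded by~\eqref{logsum}.

It remains to consider pairings. In the second sum of~\eqref{three}, two of the
three pairings vanish. If the two factors $b$ are paired, the sum over $x$
produces the constant $\Gamma$, which is annihilated by the adjacent kernel. If
the second kernel is paired with the $b$ on which it acts, we obtain the constant
$\pE[Bb]$ or $\pE[Ab]$, which is annihilated by the first kernel. So one pairing
survives for each of $AB$ and $BA$. In the third sum, the two pairings which
connect $Bb(0)$ with $Ab(x)$ survive.

\emph{Step 4: evaluation.} In each surviving pairing, $A$ and $B$ span the same
distance up to $C\ell L$. By~\eqref{AB1}--\eqref{logsum}, we may replace them by
$A_0$ and $B_0$ at a cost $\prec1/K$. By~\eqref{g},
\[
\sum_y|\nabla\dot g(y+h)-\nabla\dot g(y)|\,|\nabla g(y)|\prec1/K
\qquad\text{for }|h|\leq C\ell L .
\]
Hence we may also identify paired sites in the arguments of $\nabla g$ and
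$\nabla\dot g$. Each pair then sums to an entry of $\Gamma$.

Let $D_r=2\sum_y\nabla\dot g(y)\otimes\nabla g(y)$, and recall that $\nabla g$
and $\nabla\dot g$ are odd. Summing over $j$ and $l$, the $(i,k)$ entry of the
third sum in~\eqref{three} becomes
\[
\sum_y\bigl(\Gamma_{jl}\Gamma_{ik}\nabla_j\dot g(y)\nabla_lg(y)
+\Gamma_{jk}\Gamma_{il}\nabla_j\dot g(-y)\nabla_lg(y)\bigr)
=\tfrac12\bigl(\Gamma\tr(\Gamma D_r)-\Gamma D_r\Gamma\bigr)_{ik}.
\]
That of the second sum becomes
\[
\Gamma_{ji}\Gamma_{lk}\sum_y\bigl(\nabla_jg(-y)\nabla_l\dot g(y)
+\nabla_j\dot g(-y)\nabla_lg(y)\bigr)=-(\Gamma D_r\Gamma)_{ik}.
\]
Thus $\dot\Phi=\Gamma\tr(\Gamma D_r)-3\Gamma D_r\Gamma$ up to an error
$\prec1/K$. Finally, $q(k)=\frac12k\cdot\Sigma k+O(|k|^4)$. By Parseval's
identity and scaling,
\begin{align*}
(D_r)_{jl}&=\int_{[-\pi,\pi]^2}\frac{4r^{-2}\sin k_j\sin k_l}{(r^{-2}+q(k))^3}
\frac{\mathrm dk}{4\pi^2}\\
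&=\int_{\R^2}\frac{k_jk_l}{(1+\frac12k\cdot\Sigma k)^3}\frac{\mathrm dk}{\pi^2}
+O(1/r)=D_{jl}+O(1/r).\qedhere
\end{align*}
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:flow}]
Since $1/K\leq\delta^5$, the first claim follows from~\eqref{Sigmaexp} and
Lemma~\ref{lem:loop}. By~\eqref{Gammaexp} and the same lemma,
\[
\Gamma(\bar r)-\Gamma(KL)-(\log2)\bigl(\Gamma\tr(\Gamma D)-3\Gamma D\Gamma\bigr)
\prec\delta^5 .
\]
We have $|\Gamma|\leq\delta^2$, $|D(\Sigma(\bar r))-D(\Sigma(KL))|\prec\delta^3$
and $|D(\Sigma(KL))-D|\prec\delta^2$. Therefore
\[
\gamma(\bar r)-\gamma(KL)
-(\log2)\bigl((\tr\Gamma D)^2-3\tr((\Gamma D)^2)\bigr)\prec\delta^5 .
\]
The two eigenvalues of $\Gamma D$ are real, so
$\tr((\Gamma D)^2)\geq\frac12(\tr\Gamma D)^2$. The bracket is thus at most
$-\frac12\gamma(L)^2$. By~\eqref{Gammaexp},
$|\gamma(L)^2-\gamma(KL)^2|\prec\delta^5$.
\end{proof}

\section{Estimates in the presence of bad points}\label{sec:bad}
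We return to general $d\geq2$. The bound~\eqref{PE} is too weak for (C2) at scale
$\bar r$. We improve it by showing that a change of the environment in one small
ball hardly affects $\Pi_{\bar r}$, unless it creates a deep trap. Put
$\rho=\ell^3L$.

\begin{lemma}\label{lem:repair}
Let $\omega'\in\cE$, and let $\omega$ be a periodic environment which agrees with
$\omega'$ outside $B=V_{\rho/2}(z)+N\Z^d$. Assume that
$\max_x\Erw_{x,\omega}[\tau_{V_{3\rho}(z)}]\leq KL^2$. Then
\[
\|\Pi_{\bar r}(\omega)-\Pi_{\bar r}(\omega')\|\leq K^{-1/5}.
\]
\end{lemma}

\begin{proof}
By~\eqref{first}, all points are $(s,\Sigma)$-fair in $\omega'$ for
$L\leq s\leq K^2L$. By Corollary~\ref{cor:reg}, Lemma~\ref{lem:escape} applies in
$\omega'$ with $R$ a large constant multiple of $\bar r$. Once the walk has left
$V_R(z)$, Lemma~\ref{lem:tail} shows that with probability at least $1/2$, the
time $T=T_{\bar r}$ occurs before it moves a further distance $R/2$. So from the
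outer boundary of $V_{3\rho}(z)$, the walk avoids $B$ up to time $T$ with
probability at least $p=cK^{-1/4}$. This probability is the same in both
environments.

Let $\|f\|_\infty\leq1$, $\psi=\Pi_{\bar r}(\omega)f$,
$\psi'=\Pi_{\bar r}(\omega')f$ and $h=\psi-\psi'$. If $\tau'$ is the hitting time
of $B$, then $h(x)=\Erw_{x,\omega}[h(Y_{\tau'});\tau'<T]$. Hence
$\|h\|_\infty=\sup_B|h|$. Moreover, $|h|\leq(1-p)\|h\|_\infty$ on the outer
boundary of $V_{3\rho}(z)$ and of its periodic copies.

Let $x\in B$, and let $\tau$ be the exit time from the copy of $V_{3\rho}(z)$
around $x$. Then
\[
|\psi(x)-\Erw_{x,\omega}[\psi(Y_\tau)]|\leq2\Prw_{x,\omega}(T<\tau)
\leq2\Erw_{x,\omega}[\tau]/\bar r^2\leq1/K .
\]
Consequently $|h(x)|\leq(1-p)\|h\|_\infty+\osc_{5\rho}\psi'+1/K$. With
Lemma~\ref{lem:holder} we get $\|h\|_\infty\prec K^{1/4}\delta^{-1}K^{-1/2}$.
This suffices, because $\delta^{-1}\leq K^{1/100}$.
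\end{proof}

\begin{lemma}\label{lem:prob}
In the diffusive case, $\pP(V_{\bar r}\text{ is bad})\leq K(\bar r)^{-100d}$.
\end{lemma}

\begin{proof}
As $|\Sigma(\bar r)-\Sigma|\prec\delta^2$, we have $\Sigma(\bar r)\in\cS$.
Suppose that $\|\Pi_{\bar r}(\omega)-\Pi_{\bar r}(\omega')\|\leq K^{-1/5}$ for
some $\omega'\in\cE$. We claim that all points are $\bar r$-good in $\omega$.

Note that $K^{-1/5}=\eta^{20}$. By Lemmata~\ref{lem:contract}
and~\ref{lem:tail}, $\|\Pi_{\bar r}(\omega)-\Ph_{\bar r}(\omega)\|$ is
negligible. Now~\eqref{G1} follows from Lemma~\ref{lem:contract} and~\eqref{Q}.
Condition~\eqref{G2} follows from Lemma~\ref{lem:holder}, since
$2\delta^{-1}(\bar\sigma/\bar r)^{1/2}\leq2\eta(\bar r)^3$. This proves the claim.

Cover a period by $CK^{4d}$ balls $V_L(z)$. For each of them, let $\omega^z$ be
obtained from $\omega$ by resampling the environment in $V_{\rho/2}(z)$, together
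with its periodic copies. Then $\omega^z$ has the law of $\omega$, and it is
independent of the event that $V_L(z)$ is bad in $\omega$. By the claim and
Lemma~\ref{lem:repair}, $V_{\bar r}$ can be bad in $\omega$ only in the following
cases.
\begin{itemize}
\item We have $\omega\in\cG\setminus\cE$. This has negligible probability.
\item For some $z$, the ball $V_L(z)$ is bad in $\omega$ and
$\omega^z\notin\cE$. By (C2) and~\eqref{PE}, this has probability at most
$CK^{4d-100d-95d}$.
\item For some $z$, we have $9\rho^2\Theta_{3\rho}(z)>KL^2$. By
Lemma~\ref{lem:trap}, this has probability $\prec K^{4d-1000d}$.
\end{itemize}
The total is at most $K^{-150d}$, and $K(\bar r)\leq K^{6/5}$.
\end{proof}

\section{The drifted case}\label{sec:drift}
We return to the i.i.d.\ environment on $\Z^d$. The main theorem of Berger,
Drewitz and Ram\'irez~\cite{BDR}, in the finite box form of their Section~3.1,
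reads as follows.

\begin{theorem}[\cite{BDR}]\label{thm:bdr}
Consider a uniformly elliptic i.i.d.\ environment with $d\geq2$. Let
$l_1,\dots,l_d$ be an orthonormal basis, let $M>15d+5$, and let $R$ be an even
integer larger than a constant depending on $d$ and on the ellipticity constant.
Put
\[
B=\{y\in\Z^d:-R/2<y\cdot l_1<R,\ |y\cdot l_j|<25R^3\text{ for }j\geq2\}.
\]
Call a boundary point $y$ of $B$ frontal if $y\cdot l_1\geq R$ and
$|y\cdot l_j|<25R^3$ for $j\geq2$. Suppose that for every starting point $x$ with
$R/3\leq x\cdot l_1<R$ and $|x\cdot l_j|<R^3$ for $j\geq2$, the averaged
probability of a non-frontal exit from $B$ is less than $R^{-M}$. Then $(T')$
holds in direction $l_1$.
\end{theorem}

\begin{lemma}\label{lem:ballistic}
In the drifted case of Lemma~\ref{lem:alt}, $(T')$ holds in direction $e$.
\end{lemma}

\begin{proof}
Let $r$ and $e$ be as in that lemma. Put $R=2\lceil K^{20}L\rceil$ and
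$V=V_{3dR}$. Call a ball $V_r(z)$, $z\in\G_r\cap V_{4dR}$, \emph{defective} if
$|m_{\Ph_r}(x)-\delta re|>\delta r/4$ at one of its points. This event is local,
so by~\eqref{PE} it has probability at most $K^{-95d}$.

There are at most $CK^{20d}$ such balls, and they split into $C\ell^d$
independent families. Together with Lemma~\ref{lem:cost}, this shows that outside
an event of probability $\ee^{-\sqrt K}$, at most $K$ balls are defective and
$\kappa_L(z)\leq K$ for all $z\in\G_L\cap V_{4dR}$. Fix such an environment.

Fix a unit vector $l$ with $l\cdot e\geq1/2$, and call $x\cdot l$ the
\emph{height} of $x$. Steps of the $\Ph_r$-chain have length at most $3\ell r$.
At a point of $V$ outside the defective balls, one step multiplies the
expectation of $\exp(-\text{height}/(Kr))$ by at most
\begin{equation}\label{super}
1-\delta/(4K)+9\ell^2/K^2\leq1 .
\end{equation}

\emph{Step 1.} We claim that from any point of $V$, with probability at least
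$\beta=\exp(-K^7)$, the walk leaves $V$ without falling $2Kr$ below its initial
height.

We proceed in rounds. A round starts with $\lceil20Kr/L\rceil\leq21K^4$
successive $L$-moves in direction $l$. Each has probability at least $\ee^{-K}$,
and together they gain height $10Kr$. Then we run the $\Ph_r$-chain until it
lands in a defective ball. By~\eqref{super}, with probability at least $1/2$ this
chain never loses height $Kr$. Everything stops when the walk leaves $V$.

A completed round gains height at least $9Kr$, so different rounds end in
different defective balls. Hence there are at most $K+1$ rounds. The claim
follows, since $(\frac12\ee^{-21K^5})^{K+1}\geq\beta$.

\emph{Step 2.} Put $h=K^{15}L$. There is an interval
$[a,a+3h]\subset[-R/10,0]$ which contains no height of a point of a defective
ball. Let $p$ be the largest probability, over starting points in $V$ of height
at least $a+2h$, of falling below height $a$ by time $\tau_V$.

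By Step~1, the walk falls below $a+2h-2Kr$ by that time with probability at most
$1-\beta$. If it does, run the $\Ph_r$-chain from there until it leaves $V$ or
its height leaves $(a+h,a+2h)$. Meanwhile $Y$ stays above height $a$.
By~\eqref{super}, the chain leaves the interval downwards with probability at
most $\alpha=\exp(-K^{10})$. Thus $p\leq(1-\beta)(\alpha+p)$, and
$p\leq\alpha/\beta\leq\ee^{-K}$.

\emph{Step 3.} Complete $l_1=e$ to an orthonormal basis, and apply Step~2 with
$l=e$ and $l=(e\pm l_j)/\sqrt2$, $j\geq2$. With averaged probability at least
$1-2\ee^{-\sqrt K}$, the walk started at $0$ satisfies
\[
Y\cdot e\geq-R/10,\qquad|Y\cdot l_j|\leq Y\cdot e+R/5\quad(j\geq2)
\]
up to time $\tau_V$. It then reaches $\{y\cdot e\geq R\}$ inside $V$, with all
lateral coordinates bounded by $2R$ until that time.

The averaged law is translation invariant. So from each starting point in
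Theorem~\ref{thm:bdr}, a non-frontal exit has probability at most
$2\ee^{-\sqrt K}$. Since $K\geq(\log L)^{45}$, this is less than $R^{-15d-6}$.
\end{proof}

\section{Proofs of the main results}\label{sec:proofs}

\begin{proof}[Proof of Proposition~\ref{prop:main}]
Part (i) was shown in Section~\ref{sec:init}. For (ii), suppose that $(T')$ fails
in every direction, and let $\bar r\in(L_1,2L_1]$. By Lemma~\ref{lem:ballistic}
we are in the diffusive case. Lemma~\ref{lem:prob} gives (C2) at scale $\bar r$.

For $d\geq3$, (C1) follows from Lemma~\ref{lem:alt}, because
$\ell^C\delta^2\leq\eta(\bar r)=\chi(\bar r)$.

For $d=2$ we have $\delta=(\log L)^{-0.4275}$. Hence
$\ell^C\delta^3\leq(\log\bar r)^{-5/4}$, and (C1) follows from
Lemma~\ref{lem:flow}. Put $x=\log(KL)$, so that $\ell^C\delta^5\leq x^{-2.1}$.
The map $\gamma\mapsto\gamma-\frac12(\log2)\gamma^2$ is increasing near zero, and
$\gamma(KL)\leq3/x$ because $KL\leq L_1$. By Lemma~\ref{lem:flow},
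\[
\gamma(\bar r)\leq\frac3x-\frac{9\log2}{2x^2}+x^{-2.1}
\leq\frac3x-\frac{3\log2}{x^2}\leq\frac3{x+\log2}.
\]
This is (C3).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:ip}]
Fix $L_0$ and $\e_0$ as in Proposition~\ref{prop:main}. Suppose first that $(T')$
holds in some direction. It then holds in a rational direction. By
Sznitman~\cite{Sz02}, the walk is transient in that direction, and its first
regeneration time has moments of all orders. For a uniformly elliptic nearest
neighbor i.i.d.\ environment with $d\geq2$ and these two properties,
\cite[Theorem~1.1]{RS} gives the quenched invariance principle, with a
deterministic limiting velocity $v\neq0$ and a deterministic nondegenerate
covariance.

Otherwise, $\cond(L_1)$ holds for all $L_1$. By (C1), $\Sigma(r)$ converges to
some $\Sigma_\infty\in\cS$, and
\begin{equation}\label{Sigmarate}
|\Sigma(r)-\Sigma_\infty|\leq C\eta(r)^{5/9},\qquad
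|\Sigma_\infty-I/d|\leq C(\log L_0)^{-1/4}.
\end{equation}
Let $t_j=2^j$ and $s_j=s(t_j)$. By (C2), the probability that
$V_{2\ell(s_j)t_j}$ contains a point which is not $s_j$-good is at most
$C\ell(s_j)^{3d}K(s_j)^{-100d}$. This is summable in $j$, also for $d=2$.

By Borel--Cantelli and Lemma~\ref{lem:bm}, for almost all $\omega$ the process
$(t^{-1}Y_{t^2u})_{u\geq0}$ converges in law along $t=t_j$ to Brownian motion
with covariance $\Sigma_\infty$. Any large $t$ equals $\lambda t_j$ with
$\lambda\in[1,2)$, and the limit is continuous and scale invariant. So the
convergence holds as $t\to\infty$. The law of large numbers for the Poisson clock
transfers it to $(X_n)$. This is the assertion with $v=0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:exit}]
Since $v=0$, we are in the second case of the preceding proof. Write
$\eta=\eta(L)$ and $s=\eta^{1/2}L$, so that $\eta(s)\leq\eta^{0.999}$. By (C2),
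all points of $V_{4L}$ are $s$-good with probability at least $1-K(L)^{-90d}$. We
work on this event and allow $R\in[L,4L]$.

Let $\psi\in C^3_b(\R^d)$ be such that $\frac12\tr(\Sigma_\infty D^2\psi)$ equals
a constant $\alpha$ in the unit ball. Put $\psi_R=\psi(\cdot/R)$. Taylor's
formula,~\eqref{moments} and~\eqref{Sigmarate} give, for $y\in V_R$,
\[
\Ph_s\psi_R(y)-\psi_R(y)=\frac{s^2}{R^2}
\bigl(\alpha+O(\eta^{0.49})\|\psi\|_{C^3}\bigr).
\]
Run the $\Ph_s$-chain from $x$, and let $\nu$ be the index of the step during
which $Y$ first leaves $V_R$. This step ends within $C\ell(s)s$ of $Y_{\tau_R}$.
By optional stopping,
\begin{equation}\label{stop}
\Erw_{x,\omega}[\psi_R(Y_{\tau_R})]-\psi_R(x)
=\alpha\,\frac{s^2\Erw_{x,\omega}[\nu]}{R^2}
+O(\eta^{0.49})\|\psi\|_{C^3}\Bigl(1+\frac{s^2\Erw_{x,\omega}[\nu]}{R^2}\Bigr).
\end{equation}
Choosing $\psi(y)=|y|^2$ near the unit ball, we get
\[
s^2\Erw_{x,\omega}[\nu]=(R^2-|x|^2)/\tr\Sigma_\infty+O(\eta^{0.49})R^2 .
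\]
The mean duration of a step is $s^2$ times the probability that it is not cut,
which is $s^2(1-O(\eta^{1/2}))$. By lack of memory, the last step continues
beyond $\tau_R$ for a mean time of at most $s^2$. This proves the estimate on
sojourn times.

Next let $\psi$ be an extension of $h_f$ with $\|\psi\|_{C^3}\leq C\|f\|_{C^4}$,
which exists by the Schauder estimates. At the exit point, $\psi_R$ and
$f(\cdot/R)$ differ by at most $C\|f\|_{C^4}/R$. So~\eqref{stop} with $\alpha=0$
proves the estimate on exit laws.

Both errors are $O(\eta^{0.49})$ for all $R\in[L,4L]$. The almost sure statement
thus follows from Borel--Cantelli along $L=2^j$. The last assertion follows
from~\eqref{Sigmarate}, since $L_0$ can be taken arbitrarily large when $\e$ is
small.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor}]
If $v\neq0$, the walk is directionally transient. Let $v=0$. By the proof of
Theorem~\ref{thm:ip} and Corollary~\ref{cor:reg}, almost surely there is a dyadic
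$\rho$ such that, for every dyadic $t\geq\rho$, all points of $V_{4t}$ are
$t$-regular. Consider the chain from the proof of Lemma~\ref{lem:escape}, with
$z=0$ and $R=\infty$. By (R2), $|\cdot|^{-1/2}$ is a supermartingale along it. So
from a distant point, the walk avoids $V_{\rho/2}$ forever with positive
probability. By irreducibility, it is transient.

For $d\geq3$ the exceptional probability in Theorem~\ref{thm:exit} is $L^{-9d}$.
This gives $\mathbf{A2}$. A union bound over the centers $|x|\leq(2L)^3$ and
Borel--Cantelli along $L=2^j$ give the limit.
\end{proof}

\section{Appendix}

\begin{proof}[Proof of Lemma~\ref{lem:box}]
(i) The $(x,z)$ entry of the kernel is $\sum_y\phi(y)\xi(y)$, where
$\phi(y)=H_u(x,y)\nabla^jH_u(y,z)$. By~\eqref{heat}, for $0\leq i\leq d$,
\[
n^i|\nabla^i\phi(y)|\leq Cn^{-2d-j}\ee^{-c(|x-y|+|y-z|)/n}.
\]
Partition $\Z^d$ into cubes of side $\lfloor n\rfloor$, and sum by parts in each
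coordinate. The cube with corner $y_0$ contributes at most
\[
Cn^{-d-j}[\xi]_n\,\ee^{-c(|x-y_0|+|y_0-z|)/n}.
\]
Now sum over $z$ and over the cubes.

(ii), (iii) Shrink each box $I$ so that its corners lie on a grid of mesh
$\lceil K^{-4d}L\rceil$. If the mesh is one, nothing changes. Otherwise $[\xi]_n$
changes by at most $CK^{-4d}$, which is harmless because $s/n\geq K^{-4}$. By
periodicity, we are left with a maximum over $K^C$ boxes. Since
$K^{C/\ell}\leq C$, it suffices to bound $n^{-d}\|\sum_I\xi\|_{(\ell)}$ for one
box $I$.

Cut $I$ along a grid of mesh $h\geq C\ell s$. The sums over the pieces are
centered and bounded by $h^d$, and they split into $2^d$ independent families. If
each has variance at most $\varsigma^2$, Bernstein's inequality gives
\[
\Bigl\|\sum_I\xi\Bigr\|_{(\ell)}\prec(1+n/h)^{d/2}\varsigma+h^d .
\]
With $h=\lceil C\ell s\rceil$ and $\varsigma=h^d$ we obtain (ii).

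For (iii), note that only sites within $C\ell s$ of the boundary of a piece are
correlated with sites outside it. We can therefore take
$\varsigma^2=\nu^2h^2+\ell^Cs^3h$. With $h=\lceil C\ell s(n/s)^{2/5}\rceil$,
\[
n^{-2}\Bigl\|\sum_I\xi\Bigr\|_{(\ell)}
\prec\frac\nu n+\frac sn\Bigl(\frac sh\Bigr)^{1/2}+\frac{h^2}{n^2}
\prec\frac\nu n+\Bigl(\frac sn\Bigr)^{6/5}.\qedhere
\]
\end{proof}

\end{document}
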